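\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{\|#1\|_{\T}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\im}{Im}

\title[Sharp transition in phase for analytic potentials]{Sharp spectral transition in phase for analytic potentials: universality and its breakdown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jitomirskaya and Liu conjectured that the sharp transition in phase and the reflective hierarchy of the almost Mathieu operator extend to all even analytic potentials, for almost every frequency. We prove this for every Diophantine frequency and every phase at all supercritical energies of acceleration one. We disprove it at acceleration two: for an explicit class of large even potentials, singular continuous spectrum occurs at phases with no exponential reflection resonances. We also find the law that replaces the conjectured one. For any analytic potential, if a supercritical energy of acceleration $\kappa$ has generalized eigenfunctions on $2\kappa$ orbits of phases, then the sharp localization threshold and the exact decay rates are given by the joint resonances between these orbits.
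\end{abstract}

\maketitle

\section{Introduction}

When the Lyapunov exponent of a quasiperiodic operator is positive, its spectral type is a matter of arithmetic. A solution that decays away from one site can rise again at a distant site where the potential supports nearly the same energy. If these resonances are weak in comparison with the Lyapunov exponent, one has Anderson localization, that is, pure point spectrum with exponentially decaying eigenfunctions. If they are strong, the spectrum is singular continuous.

We consider the operators
\begin{equation}
(H_\theta u)(m)=u(m+1)+u(m-1)+v(\theta+m\alpha)u(m)
\end{equation}
on $\ell^2(\Z)$, with $v$ real analytic on $\T=\R/\Z$. Two kinds of resonances can be read off from $\alpha$ and $\theta$. The first comes from almost repetitions of the potential \cite{AS}. It plays no role when $\alpha$ is Diophantine, that is, belongs to one of the compact sets
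\[
DC(\gamma,\tau)=\{\alpha\in\T:\ \tn{m\alpha}\ge\gamma|m|^{-\tau}\text{ for all }m\ne0\},\qquad \gamma>0,\ \tau>1 .
\]
We assume this throughout. The second comes from almost reflections of an even potential \cite{JS}, and has strength
\begin{equation}
\delta(\alpha,\theta)=\limsup_{|k|\to\infty}\frac{-\ln\tn{2\theta+k\alpha}}{|k|}.
\end{equation}

For the almost Mathieu operator, $v=2\lambda\cos2\pi x$ with $\lambda>1$, sharp transitions of both kinds were predicted in \cite{J95}. The transition in frequency was established in \cite{AYZ,JL1}. The transition in phase, at $\ln\lambda=\delta(\alpha,\theta)$, was established by Jitomirskaya and Liu \cite{JL}; see also \cite{GYZ}. They also found the exponential asymptotics of the eigenfunctions and their self-similarity under alternating reflections.

In the introduction to \cite{JL} they conjectured that this picture is universal. For an even analytic $v$ and almost every $\alpha$, there should be only finitely many exponentially strong resonances of any other kind, so that their results should hold with the Lyapunov exponent $L(E)$ in place of $\ln\lambda$. The set of frequencies is understood to be independent of $\theta$, since for a fixed $\theta$ one has $\delta(\alpha,\theta)=0$ for almost every $\alpha$.

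In this paper we settle the conjecture. The answer depends on Avila's acceleration. For integers $a\le b$ let
\[
A_{a,b}(z)=A(z+(b-1)\alpha)\cdots A(z+a\alpha),\qquad A(z)=\begin{pmatrix}E-v(z)&-1\\1&0\end{pmatrix},
\]
and
\[
L(E,y)=\inf_{n\ge1}\frac1n\int_\T\ln\|A_{0,n}(x+iy)\|\,dx,\qquad L(E)=L(E,0).
\]
By \cite{A}, $L(E,y)=L(E)+2\pi\kappa(E)|y|$ for small $|y|$, where the acceleration $\kappa(E)$ is a nonnegative integer. It is positive if $E$ is in the spectrum and $L(E)>0$. Let $\Sigma_1$ be the set of $E$ in the spectrum with $L(E)>0$ and $\kappa(E)=1$. These are the supercritical Type~I energies of \cite{GJY}.

\begin{theorem}\label{T1}
Let $v$ be even and $\alpha$ Diophantine. For every $\theta$,
\begin{enumerate}
\item[1.] $H_\theta$ has Anderson localization on $\{E\in\Sigma_1: L(E)>\delta(\alpha,\theta)\}$;
\item[2.] $H_\theta$ has purely singular continuous spectrum on $\{E\in\Sigma_1: L(E)<\delta(\alpha,\theta)\}$.
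\end{enumerate}
\end{theorem}

\noindent{\bf Remark.}
\begin{enumerate}
\item Part 2 follows from \cite[Theorem 4.2]{JL}. The new statement is part 1.
\item For $\lambda>1$, $\Sigma_1$ is the whole spectrum of the almost Mathieu operator and of its small analytic perturbations \cite{A}.
\item For even $v$, localization on $\Sigma_1$ at nonresonant phases is due to Han and Schlag \cite{HS}. The transition in frequency was extended to Type~I by Ge and Jitomirskaya \cite{GJ} and, for even $v$, by Han \cite{H}.
\end{enumerate}

A generalized eigenfunction is a nonzero polynomially bounded solution of $H_\theta\phi=E\phi$. For any solution we write $U(m)=(\phi(m),\phi(m-1))^t$, so that $U(b)=A_{a,b}(\theta)U(a)$. We abbreviate $L=L(E)$.

The following are the profiles of \cite{JL}. Given $n\neq0$, let $k$ minimize $\eta=\tn{2\theta+k\alpha}$ over $|k|\le2|n|$. Put
\begin{align*}
f(n)&=e^{-L|n|}+\eta^{-1}e^{-L(|k|+|n-k|)}&&\text{if $\eta\neq0$ and $k/n>0$},\\
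g(n)&=\eta\, e^{L|n|}+e^{L(2|k|-|n|)}&&\text{if $\eta\ne0$ and $0<k/n\le1$}.
\end{align*}
In the remaining cases put $f(n)=e^{-L|n|}$ and $g(n)=e^{L|n|}$, respectively.

\begin{theorem}\label{T2}
Let $v$ be even, $\alpha$ Diophantine, $E\in\Sigma_1$ and $L>\delta(\alpha,\theta)$. Let $\phi$ be a generalized eigenfunction of $H_\theta$ at energy $E$.
\begin{enumerate}
\item[1.] As $|n|\to\infty$, $\|U(n)\|=f(n)e^{o(n)}$, and the transfer matrix from $0$ to $n$ has norm $g(n)e^{o(n)}$.
\item[2.] Let $0<2\eps<\varsigma<\delta(\alpha,\theta)$. Let $K_1,K_2,\dots$ be the integers with $\tn{2\theta+K\alpha}\le e^{-\varsigma|K|}$, ordered by absolute value. There are numbers $c_i$ with
\[
|c_i|=e^{-L|K_i|+o(K_i)}/\tn{2\theta+K_i\alpha}
\]
such that, whenever $i_0>\dots>i_s$ with $i_s$ large, and $2L|m|\le(\varsigma-2\eps)|K_{i_s}|$,
\[
\left|\frac{\phi\big(K_{i_0}-K_{i_1}+\dots+(-1)^s(K_{i_s}-m)\big)}{c_{i_0}\cdots c_{i_s}}-\phi(m)\right|\le e^{-\eps|K_{i_s}|}\|U(m)\| .
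\]
\end{enumerate}
\end{theorem}

Part 2 is the reflective hierarchy. In \cite{JL} the copies of the central profile are identified up to subexponential factors, and the uncertainty in their position grows with the depth $s$. Here the relative error is exponentially small and the position is exact at every depth.

Beyond acceleration one the conjecture fails, already at the level of the spectral type.

\begin{theorem}\label{T3}
Let $w$ be even and real analytic, with minimal period one. Suppose that $w$ takes some regular value exactly four times on $\T$. There is $\lambda_0=\lambda_0(w,\gamma,\tau)$ with the following property. If $v=\lambda w$ with $\lambda\ge\lambda_0$, and $\alpha\in DC(\gamma,\tau)$ has unbounded partial quotients, then there is a phase $\theta$ such that $\delta(\alpha,\theta)=0$ and $H_\theta$ has nontrivial singular continuous spectrum in $\{E:L(E)>0,\ \kappa(E)=2\}$.
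\end{theorem}

\noindent{\bf Remark.}
\begin{enumerate}
\item The hypothesis on $w$ is open. It holds for $w=\cos2\pi x+\cos4\pi x$.
\item Almost every number has unbounded partial quotients. So for a single potential the conjecture fails on a set of frequencies of measure as close to one as we like.
\item The phase is exceptional. Localization holds for almost every $(\alpha,\theta)$ \cite{BG} and, at large coupling, for fixed Diophantine $\alpha$ and almost every $\theta$ \cite{CSZ}.
\end{enumerate}

Theorem \ref{T3} raises the question of what replaces $\delta(\alpha,\theta)$. The answer does not involve symmetry. Let $\theta_1,\dots,\theta_{2\kappa}$ lie on distinct orbits of the rotation by $\alpha$. For $n\ne0$ put
\begin{equation}\label{R}
R_j(n)=\prod_{i\ne j}\ \min_{0<m/n\le1}\tn{\theta_j+m\alpha-\theta_i},\qquad
\delta_j=\limsup_{|n|\to\infty}\frac{-\ln R_j(n)}{|n|}.
\end{equation}
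Put also $F_j(n)=e^{-L|n|}/R_j(n)$ and $F_j(0)=1$.

\begin{theorem}\label{T4}
Let $v$ be any real analytic potential, $\alpha$ Diophantine, $L=L(E)>0$ and $\kappa=\kappa(E)$. Then $E$ is an eigenvalue of $H_\theta$ for at most $2\kappa$ orbits $\theta+\alpha\Z$. Suppose that $\theta_1,\dots,\theta_{2\kappa}$ lie on distinct orbits, and that each $H_{\theta_j}$ has a generalized eigenfunction $\phi_j$ at energy $E$.
\begin{enumerate}
\item[1.] If $L>\max_j\delta_j$, then every $\phi_j$ decays exponentially.
\item[2.] If $L<\max_j\delta_j$, then some $\phi_j$ is not in $\ell^2$.
\item[3.] If all $\phi_j$ are in $\ell^2$, then for every $j$
\[
\liminf_{|n|\to\infty}\frac{-\ln\|U_j(n)\|}{|n|}=L-\delta_j .
\]
If moreover $\delta_j<L$, then $\sup_{m/n\ge1}\|U_j(m)\|=e^{o(n)}\sup_{m/n\ge1}F_j(m)$.
\end{enumerate}
\end{theorem}

For even $v$ the phases come in pairs $\pm\theta$. If $\kappa=1$, one pair exhausts them, and $\delta_1=\delta_2=\delta(\alpha,\theta)$. If $\kappa\ge2$, there is room for other pairs, and resonances with them count as much as reflections do. We do not claim that $2\kappa$ such orbits exist at every energy, and we do not decide the spectral type on the transition line.

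Our starting point is the interpolation argument of Jitomirskaya \cite{J99}, combined with the idea of Han and Schlag \cite{HS} that the acceleration counts zeros. We use it with multiplicities, to find the exact order of vanishing in the phase of a normalized transfer matrix. The heights of the resonant peaks then come from Newton's interpolation formula, which gives upper and lower bounds at once. The Wronskian comparisons are modelled on \cite{JS,JL}. The proof of Theorem \ref{T3} splits eigenvalues repeatedly at avoided crossings, a mechanism used in \cite{Sin,FSW,GS} to study gaps and localization.

Section \ref{pre} collects the preliminaries. Theorem \ref{T4} is proved in Section \ref{loc}, Theorems \ref{T1} and \ref{T2} in Section \ref{refl}, and Theorem \ref{T3} in Section \ref{sc}. Two technical statements, Theorem \ref{count} and Lemma \ref{box}, are proved in Appendices A and B.

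\section{Preliminaries}\label{pre}

The Lyapunov exponent of an analytic $2\times2$ cocycle, not necessarily invertible, is jointly continuous in the frequency and the cocycle at irrational frequencies \cite{AJS}. Together with the uniform subadditive theorem \cite{F}, this gives
\begin{equation}\label{upper}
\|A_{0,m}(x+iy)\|\le C_\eps e^{m(L(E,y)+\eps)}.
\end{equation}
The constant is uniform on compact families of cocycles with irrational frequencies and finite exponents.

Uniformly in $\alpha\in DC(\gamma,\tau)$, $x\in\R$ and $m_0$, for fixed $h>0$,
\begin{equation}\label{sine}
\begin{gathered}
\sum_{0\le m<N}\ln|2\sin\pi(x\pm ih+m\alpha)|=\pi hN+o(N),\\
\sum_{0\le m<N,\ m\ne m_0}\ln|2\sin\pi(x+m\alpha)|\le o(N).
\end{gathered}
\end{equation}
The last sum equals $o(N)$ if $m_0$ minimizes $\tn{x+m\alpha}$. Indeed, the first two claims follow from equidistribution. For the third, at most $1+CNr^{1/\tau}$ of the points lie within $r$ of $\Z$. So the $\eps N$ closest points, other than $x+m_0\alpha$, contribute $O(N\eps\ln\frac1\eps)$.

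For any solution and $a\le m\le b$,
\begin{equation}\label{basic}
\|A_{a,b}\|\,\|U(m)\|\le\|U(a)\|\,\|A_{m,b}\|+\|U(b)\|\,\|A_{a,m}\|.
\end{equation}
To see this, apply $\det(X,Y)U=\det(U,Y)X+\det(X,U)Y$ with $U=U(m)$, $X=A_{a,m}\xi$ and $Y=A_{m,b}^{-1}\xi'$, and maximize over unit vectors $\xi,\xi'$.

If $\phi,\phi'$ are solutions for $(\theta,E)$ and $(\theta',E')$, their Wronskian $W(m)=\det(U(m),U'(m))$ satisfies
\begin{equation}\label{wr}
W(m+1)-W(m)=\big(E-E'-v(\theta+m\alpha)+v(\theta'+m\alpha)\big)\phi(m)\phi'(m).
\end{equation}

\subsection*{Asymptotic notation}
We work with sequences of data $(v,\alpha,E,n)$ in which $n\to\infty$, and suppress the index. Phases, sites and solutions may depend on the index too. All limits are taken along a fixed free ultrafilter, so they always exist. An asymptotic statement that holds along every sequence and every ultrafilter holds in the usual sense.

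We write $X\lesssim Y$ if $|X|\le|Y|e^{o(nL)}$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. We call $X$ \emph{negligible} if $|X|\le e^{-cnL}$ for some $c>0$. Thus any $X\lesssim1$ is either negligible or $\approx1$. We write $x\sim y$ if $x-y$ is negligible; for phases this is understood modulo one. Sites such as $\eps n$ are rounded to integers.

Let $B_{a,b}=e^{-L(b-a)}A_{a,b}$. We always assume that $\gamma,\tau$ are fixed, that $L$ is bounded away from zero, and that for a fixed integer $\kappa$ and a fixed $h>0$:
\begin{itemize}
\item[(H1)] for each $C$, $\|B_{a,b}(z)\|\lesssim1$ uniformly for $b-a\le Cn$ and $|\im z|\le1/n$;
\item[(H2)] $\|B_{0,N}(z)\|\le e^{(2\kappa+\frac12)\pi hN}$ for $|\im z|=h$ and $N\ge n$.
\end{itemize}
By \eqref{upper}, these hold when $v,\alpha,E$ are fixed, $L>0$, $\kappa=\kappa(E)$ and $h$ is small. The data will vary only in Section \ref{sc}.

Let $G$ be a scalar, vector or matrix function, holomorphic and $\lesssim1$ on $|\im z|\le1/n$. Its Taylor coefficients $G^{[j]}$ at a real point $x$ are $\lesssim1$ for each $j$. The \emph{order} $\ord_xG\in\{0,1,\dots,\infty\}$ is the least $j$ for which $G^{[j]}$ is not negligible. It has the following properties.
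\begin{itemize}
\item[(O1)] The order of a product is at least the sum of the orders.
\item[(O2)] If $z_0,\dots,z_j\sim x$, the divided difference $G[z_0,\dots,z_j]$ differs negligibly from $G^{[j]}$. In particular, the order is the same at $x$ and at any real $x'\sim x$.
\item[(O3)] Suppose that for every $\eps>0$ we can write $G=XG_\eps Y$ with $\ord_xG_\eps\le j$. Here each of $X,Y$ is absent, or is a matrix $B_{a,b}$ or $\adj B_{a,b}$ with $b-a\le\eps n$. Then $\ord_xG\le j$.
\item[(O4)] A real scalar $G$ of order one at $x$ has a real zero $x'$ with $x'-x\lesssim G(x)$.
\end{itemize}
The first is Leibniz's rule, the second is Cauchy's formula, and the last is the intermediate value theorem. For (O3), note that $X^{-1},Y^{-1}\lesssim e^{2\eps nL}$. Hence $\max_{i\le j}\|G^{[i]}\|\gtrsim e^{-4\eps nL}$ for every $\eps$.

\section{Localization}\label{loc}

Call real $x,x'$ \emph{linked} if $x+m\alpha\sim x'$ for some $m=O(n)$. This is an equivalence relation.

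\begin{theorem}[Counting Theorem]\label{count}
If no two of $x_1,\dots,x_s$ are linked and $b=O(n)$, then $\sum_i\ord_{x_i}B_{-b,b}\le2\kappa$.
\end{theorem}

Call $y$ \emph{singular} if $H_y\phi=E\phi$ has a solution with $\|U(0)\|\approx1$ and $\|U(m)\|\lesssim1$ for $|m|\le cn$, for some $c>0$. By \eqref{basic},
\begin{equation}\label{sing}
\|B_{-\eps n,\eps n}(y)\|\lesssim e^{-\eps nL},\qquad0<\eps\le c.
\end{equation}

Singular points $y_1,\dots,y_{2\kappa}$ form a \emph{full system} if $y_i+m\alpha\not\sim y_j$ whenever $i\ne j$ and $m=o(n)$. Given such a system, a \emph{resonant site} of $x$ is an integer $k=O(n)$ with $x+k\alpha\sim y_i$ for some $i$. By the Diophantine condition there is at most one for each $i$. Different sites have different limits $k/n$. We say that $k$ is \emph{inside} $(a,b)$ if $\lim a/n<\lim k/n<\lim b/n$.

\begin{lemma}\label{order}
Given a full system, a real $x$ and $a,b=O(n)$, the order $\ord_xB_{a,b}$ equals the number of resonant sites of $x$ inside $(a,b)$.
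\end{lemma}

\begin{proof}
By \eqref{sing} and (O1), the order is at least this number. Apply Theorem \ref{count} to $x$ together with one $y_i$ from each class that does not contain $x$. These points have $2\kappa$ resonant sites in total. Hence $\ord_xB_{-b',b'}$ equals the number of all resonant sites of $x$, once $b'/n$ is a large constant.

If neither $a$ nor $b$ is within $o(n)$ of a resonant site, cut $(-b',b')$ at $a$ and $b$. By (O1), the lower bound must be an equality on each of the three pieces. The remaining case follows from (O3).
\end{proof}

If $\ord_xB_{a,b}=0$, then every solution at a phase $y\sim x$ satisfies
\begin{equation}\label{tent}
\|U(m)\|\approx\max\big\{\|U(a)\|e^{-L(m-a)},\ \|U(b)\|e^{-L(b-m)}\big\},\qquad a\le m\le b.
\end{equation}
The upper bound is \eqref{basic} and the lower bound is (H1). So a solution is determined, up to factors $\approx1$, by its size at the resonant sites and at the endpoints.

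For the rest of this section $v,\alpha,E$ are fixed and $\|U_j(0)\|=1$.

\begin{lemma}\label{pair}
If $H_\theta$ and $H_{\theta'}$ have $\ell^2$ eigenfunctions at energy $E$, then $\tn{\theta+k\alpha-\theta'}\ge e^{-C|k|}$ for large $|k|$.
\end{lemma}

\begin{proof}
Let $\eta$ be the left-hand side, and normalize $\|U(0)\|=\|U'(0)\|=1$. By \eqref{wr}, the Wronskian of $\phi(\cdot+k)$ and $\phi'$ is $O(\eta)$. So $U(k)=cU'(0)+O(\eta)$ with $c$ bounded. Going back $k$ steps gives $U(0)=cU'(-k)+O(\eta e^{C'|k|})$, and $U'(-k)\to0$.
\end{proof}

Now let $\theta_j,\phi_j$ be as in Theorem \ref{T4}, and assume that
\begin{equation}\label{either}
\text{either all $\phi_j\in\ell^2$,\quad or all $\delta_j<L$.}
\end{equation}
In both cases $\tn{\theta_j+m\alpha-\theta_i}\ge ce^{-C|m|}$ for $i\ne j$ and all $m$. Hence the $\theta_j$ form a full system. The next lemma is the main step.

\begin{lemma}\label{heights}
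Assume \eqref{either}. Let $0=k_0<k_1<\dots<k_r$ be the nonnegative resonant sites of $\theta_j$. Then for $0\le J\le r$,
\[
\max_{l\ge J}\|U_j(k_l)\|\approx\max_{l\ge J}F_j(k_l).
\]
\end{lemma}

\begin{proof}
Let $\theta_j+k_l\alpha\sim\theta_{j(l)}$. Put $z_l=\theta_{j(l)}-k_l\alpha$, lifted to a real number near $z_0=\theta_j$. Then $u_l(m)=U_{j(l)}(m-k_l)$ is a solution at phase $z_l$. It satisfies $\|u_l(k_l)\|=1$ and $\|u_l(m)\|\lesssim1$ for $m=O(n)$. The differences $z_i-z_l$, $i\neq l$, are negligible, but at least $e^{-Cn}$ in size. Define
\[
p_l(z)=e^{-Lk_l}\prod_{l<i\le r}|z-z_i|.
\]
By the Diophantine condition,
\begin{equation}\label{F}
F_j(m)\approx e^{-Lm}\prod_{0<k_l\le m}|z_0-z_l|^{-1},\qquad 0\le m=O(n).
\end{equation}
In particular, $F_j(k_l)\approx p_l(z_0)/p_0(z_0)$.

Let $b/n$ be a large constant. Choose a coordinate vector $\xi$ such that $\adj B_{0,b}\,\xi$ has order $r$ at $z_0$. Consider the solution
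\[
\Psi(m;z)=e^{-Lb}A_{m,b}(z)^{-1}\xi=e^{-Lm}\adj B_{m,b}(z)\,\xi .
\]
We claim that
\begin{equation}\label{ordpsi}
e^{Lk_l}\Psi(k_l;\cdot)\ \text{ has order exactly }r-l .
\end{equation}
The order is at least $r-l$ by Lemma \ref{order}. For $m=k_l+\eps n$ we have $\adj B_{0,b}=\adj B_{0,m}\adj B_{m,b}$, and the first factor has order $l$. So $\adj B_{m,b}\,\xi$ has order at most $r-l$, and (O3) gives \eqref{ordpsi}.

The Wronskian of $\Psi(\cdot;z_l)$ and $u_l$ is $\lesssim e^{-Lb}$, as one sees at $m=b$. Therefore, for some numbers $c_l$,
\begin{equation}\label{nodes}
\Psi(m;z_l)=c_lu_l(m)+O(e^{-Lb+Cn}),\qquad0\le m\le k_r,
\end{equation}
with $C$ independent of $b/n$. Fix $b/n$ so large that this error is negligible relative to $e^{-Lk_r}$, even after division by $r$ differences $z_i-z_l$. We omit it from now on.

Let $(I_i)$ be the statement that, for all coefficients $t_s$,
\[
\max_{l\ge i}\Big\|\sum_{s\ge i}t_su_s(k_l)\Big\|\gtrsim\max_{s\ge i}|t_s| .
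\]

\emph{Step 1. If $(I_i)$ holds, then}
\begin{equation}\label{dd}
\Psi(m;\cdot)[z_i,\dots,z_r]\lesssim e^{-Lk_i}\quad(0\le m\le k_r),\qquad c_i\lesssim p_i(z_i).
\end{equation}
By \eqref{nodes}, the divided difference equals $\sum_{s\ge i}t_su_s(m)$, where
\[
t_s=c_s\prod_{s'\ge i,\ s'\ne s}(z_s-z_{s'})^{-1}.
\]
At $m=k_l$ with $l\ge i$, it is $\lesssim e^{-Lk_l}\le e^{-Lk_i}$ by (O2). So all $t_s\lesssim e^{-Lk_i}$, which gives both claims.

\emph{Step 2. If $(I_i)$ holds for all $i>J$, then for $z\sim z_0$}
\begin{equation}\label{newton}
\max_{l\ge J}\|\Psi(k_l;z)\|\approx\max_{l\ge J}p_l(z).
\end{equation}
Write $\Psi_l=\Psi(k_l;\cdot)$. Newton's formula reads
\[
\Psi_l(z)=\Psi_l[z,z_{l+1},\dots,z_r]\prod_{s>l}(z-z_s)+\sum_{i>l}\Psi_l[z_i,\dots,z_r]\prod_{s>i}(z-z_s).
\]
The first term has norm $\approx p_l(z)$, by \eqref{ordpsi} and (O2). The $i$-th term of the sum is $\lesssim p_i(z)$, by \eqref{dd}. This gives the upper bound. For the lower bound, take the largest $l\ge J$ for which $p_l(z)\approx\max_{i\ge J}p_i(z)$. For this $l$ the first term dominates.

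\emph{Step 3. $(I_i)$ holds for every $i$.}
If all eigenfunctions are in $\ell^2$, then $u_s(k_l)\to0$ for $s\ne l$. It suffices to look at the $l$ with the largest $|t_l|$.

Suppose instead that all the exponents \eqref{R} are less than $L$. If $u_s(k_l)$ is negligible whenever $i\le s<l$, then $(I_i)$ follows by solving for $t_r,t_{r-1},\dots,t_i$ in turn. We prove this negligibility by downward induction on $s$. Assume it for all $s>J$. Apply \eqref{newton} at $z=z_J$, once with $J$ and once with $J+1$. By \eqref{nodes},
\[
\max_{l>J}\|u_J(k_l)\|\lesssim\max_{l>J}\frac{p_l(z_J)}{p_J(z_J)}\le\max_{l>J}F_{j(J)}(k_l-k_J).
\]
This is negligible because $\delta_{j(J)}<L$.

\emph{Step 4.} By \eqref{newton}, $c_0\approx\max_lp_l(z_0)$. By \eqref{dd}, $c_0\lesssim p_0(z_0)$. Hence $c_0\approx p_0(z_0)$. Dividing \eqref{newton} at $z=z_0$ by $c_0$ proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T4}.}
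Suppose there were $2\kappa+1$ orbits with $\ell^2$ eigenfunctions. By Lemma \ref{pair}, the first $2\kappa$ phases form a full system, and the last has no resonant site of size $o(n)$. Then Lemma \ref{order} contradicts \eqref{sing}.

Now assume \eqref{either}. We treat $n\to+\infty$; the other side follows on replacing $\alpha$ by $-\alpha$. Between consecutive resonant sites, \eqref{tent} applies. Applying it also from $k_r$ to a large multiple of $n$ gives
\begin{equation}\label{beyond}
\|U_j(m)\|\approx\|U_j(k_r)\|e^{-L(m-k_r)},\qquad k_r\le m=O(n).
\end{equation}
Let $C>\max(1,\lim k_r/n)$, and let $k_J$ be the last site with $k_J\le n$. Then
\[
\max_{n\le m\le Cn}\|U_j(m)\|\approx\max\Big\{e^{-L(n-k_J)}\max_{l\ge J}\|U_j(k_l)\|,\ \max_{l>J}\|U_j(k_l)\|\Big\}.
\]
By \eqref{F}, the same formula holds with $F_j$ in place of $\|U_j\|$. So Lemma \ref{heights} gives
\begin{equation}\label{window}
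\max_{n\le m\le Cn}\|U_j(m)\|\approx\max_{n\le m\le Cn}F_j(m).
\end{equation}

Let $\rho\ge0$ and $\rho'$ be the lower limits of $-n^{-1}\ln\|U_j(n)\|$ and of $-n^{-1}\ln F_j(n)$. Along a sequence realizing $\rho'$, \eqref{window} gives $\rho'\ge\rho\geq 0$. Along a sequence realizing $\rho$, it then gives $\rho\ge\rho'$. Combining the two sides, the decay rate of $\phi_j$ is $L-\delta_j\ge0$. This proves parts 1 and 2 and the first claim of part 3. If $\delta_j<L$, the sites $m>Cn$ do not affect either supremum when $C$ is large, so the last claim follows from \eqref{window}. \qed

\section{Universal reflective hierarchical structure}\label{refl}

Here $v$ is even, $E\in\Sigma_1$, and $\phi$ is a generalized eigenfunction of $H_\theta$ with $\|U(0)\|=1$. We take $n>0$.

\medskip
\noindent{\bf Proof of Theorem \ref{T1} and of part 1 of Theorem \ref{T2}.}

\emph{Case 1: $2\theta\notin\alpha\Z+\Z$.} The function $\phi(-m)$ is a generalized eigenfunction of $H_{-\theta}$. So Theorem \ref{T4} applies to $\theta_1=\theta$ and $\theta_2=-\theta$, with $\delta_1=\delta_2=\delta(\alpha,\theta)$. Thus $\phi\notin\ell^2$ if $L<\delta(\alpha,\theta)$, and $\phi$ decays exponentially if $L>\delta(\alpha,\theta)$. Assume the latter.

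There is at most one positive resonant site. If there is none, then $\|U(n)\|\approx e^{-Ln}$ by \eqref{beyond}. Also $\|A_{0,n}\|\approx e^{Ln}$ by Lemma \ref{order}. These agree with $f(n)$ and $g(n)$.

Otherwise let $k$ be that site, and let $\eta=\tn{2\theta+k\alpha}$. Lemma \ref{heights} gives $\|U(k)\|\approx\eta^{-1}e^{-Lk}$. By \eqref{tent} and \eqref{beyond},
\[
\|U(n)\|\approx e^{-Ln}+\eta^{-1}e^{-L(k+|n-k|)}.
\]
If $k\le2n$, then $k$ is the minimizer in the definition of $f$, and this is $f(n)$. If $k>2n$, both this expression and $f(n)$ are $\approx e^{-Ln}$.

If $n\le k$, Lemma \ref{order} gives $\|A_{0,n}\|\approx e^{Ln}\approx g(n)$. If $n>k$, then \eqref{basic} with $m=k$ gives $\|A_{0,n}\|\lesssim\eta e^{Ln}+e^{L(2k-n)}$. The matching lower bounds are $\|A_{0,n}\|\ge\|U(n)\|^{-1}$ and $\|A_{0,n}\|\ge\|A_{0,k}\|/\|A_{k,n}\|$.

\emph{Case 2: $2\theta+k\alpha\in\Z$ for a fixed $k$.} Now $\delta(\alpha,\theta)=0$. Take $b=\eps n$ and $a=k+1-b$. By evenness,
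\[
B_{a,b}(\theta-z)=D\,B_{a,b}(\theta+z)^t\,D,\qquad D=\operatorname{diag}(1,-1).
\]
So the first Taylor coefficient of $B_{a,b}$ at $\theta$ has the form $\left(\begin{smallmatrix}0&t\\t&0\end{smallmatrix}\right)$. The zeroth is negligible by \eqref{sing}. Since $\det B_{a,b}$ is constant, its $z^2$ coefficient vanishes, which shows that $t$ is negligible. Thus $\ord_\theta B_{a,b}\ge2$.

By Theorem \ref{count} and (O1), $\ord_\theta B_{\eps n,Cn}=0$ for all $\eps$ and $C$. By (O3), $\ord_\theta B_{0,Cn}=0$. Hence $\|A_{0,n}\|\approx e^{Ln}$, and \eqref{tent} with large $C$ gives $\|U(n)\|\approx e^{-Ln}$.

Spectral measures are supported on energies that have a generalized eigenfunction \cite{Ber}. For every $\theta$, there is no absolutely continuous spectrum where $L>0$ \cite{LS}. Theorem \ref{T1} follows. \qed

\medskip
\noindent{\bf Proof of part 2 of Theorem \ref{T2}.}
Let $K=K_i$, say $K>0$. Put $n=K$ and $\eta=\tn{2\theta+K\alpha}$. The function $\hat\phi(m)=\phi(K-m)$ is a solution at the phase $-\theta-K\alpha$, which is at distance $\eta$ from $\theta$.

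By \eqref{beyond} and exponential decay, $\sup_{m\ge K}\|U(m)\|\approx\|U(K)\|\approx\eta^{-1}e^{-LK}$. Summing \eqref{wr} over $m<0$ gives $\det(U(0),\hat U(0))\lesssim\eta\|U(K)\|$. Hence there is $c_i\approx\|U(K)\|$ with $\hat U(0)-c_iU(0)\lesssim\eta c_i$.

By (H1) and Cauchy's estimate, the $m$-step transfer matrices at the two phases differ by $\lesssim\eta e^{L|m|}$. Since $\|U(m)\|\gtrsim e^{-L|m|}$,
\[
\|\hat U(m)-c_iU(m)\|\lesssim\eta e^{2L|m|}|c_i|\,\|U(m)\|\le e^{-2\eps K}|c_i|\,\|U(m)\|
\]
for $2L|m|\le(\varsigma-2\eps)K$.

By the Diophantine condition, $|K_{i+1}|\ge ce^{c|K_i|}$ for large $i$. So each site $K_{i_l}-K_{i_{l+1}}+\dots\pm m$ lies in the window of $K_{i_{l-1}}$, and we can iterate. The relative errors add up to less than $e^{-\eps|K_{i_s}|}$. \qed

\section{Singular continuous spectrum}\label{sc}

We now prove Theorem \ref{T3}. We follow an eigenvalue of $H_\theta$ together with a second phase $\tilde\theta$ that has the same eigenvalue. Moving $\theta$ slightly, we make $\theta-\tilde\theta$ resonant while $2\theta$ stays nonresonant. This splits the eigenvalue in two. Then we repeat the procedure on both halves.

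\subsection{Setting}
Let $E_*$ be the regular value and $\pm x_1,\pm x_2$ its preimages, with $0<x_1<x_2<\frac12$. The number $\mu_*=-w'(x_1)/w'(x_2)$ is positive.

Suppose that $\mu_*$ were constant as $E_*$ varies. Then $w(x)=w(c-\mu_*x)$ on an interval, hence on $\R$. Comparing $\sup|w'|$ gives $\mu_*=1$. Then $c=x_1+x_2\in(0,1)$ would be a period of $w$. So, moving $E_*$ slightly, we may assume that $\mu_*$ is irrational.

The cocycle $\lambda^{-1}A$, with $E/\lambda$ as a parameter, extends continuously to $\lambda=\infty$. There its exponent is $\int\ln|E/\lambda-w(x+iy)|\,dx$. For $E/\lambda=E_*$ and $|y|\le h$ with $h$ small, this equals a constant plus $4\pi|y|$, by Jensen's formula. By continuity there are a compact interval $I$ around $E_*$ and $\lambda_1\ge3$ such that
\begin{equation}\label{large}
|L(E)-\ln\lambda|\le\tfrac1{10}\ln\lambda,\qquad L(E,\pm h)-L(E)\le\tfrac{17}4\pi h
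\end{equation}
whenever $\lambda\ge\lambda_1$, $E/\lambda\in I$ and $\alpha\in DC(\gamma,\tau)$. In particular, $\kappa(E)\le2$ there. Applying \eqref{upper} to $\lambda^{-1}A$, we see that every sequence of such data satisfies (H1) and (H2) with $\kappa=2$, even if $\lambda\to\infty$.

Let $H_{z,\Lambda}$ be the restriction of $H_z$ to an interval $\Lambda$, and let $P_\Lambda(z,E)=\det(E-H_{z,\Lambda})$.

\begin{lemma}\label{box}
Given a full system, let $k_1,\dots,k_r$, $r\ge1$, be the resonant sites of $x$ inside $(-b,b)$, where $b=O(n)$. There is an interval $\Lambda$ with $[-b+1,b-2]\subset\Lambda\subset[-b,b-1]$ such that, for all real $y\sim x$ and $E'\sim E$:
\begin{enumerate}
\item[(a)] $e^{-2Lb}P_\Lambda(\cdot,E')$ has order $r$ at $x$, and differs from $e^{-2Lb}P_\Lambda(\cdot,E)$ by $\lesssim|E-E'|$;
\item[(b)] a unit eigenvector of $H_{y,\Lambda}$ with eigenvalue $E'$ satisfies $\phi(m)\lesssim\max_le^{-L|m-k_l|}$;
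\item[(c)] all but at most $r$ eigenvalues of $H_{y,\Lambda}$ are at distance $\gtrsim1$ from $E$.
\end{enumerate}
\end{lemma}

\subsection{Continuation of states}
Consider tuples $S=(\theta,\tilde\theta,E,\phi,\tilde\phi)$, where $\phi,\tilde\phi$ are real unit vectors in $\ell^2(\Z)$. We say that $S$ lies \emph{over} $\theta$. The distance between two tuples is the sum of the distances between their entries, with energies divided by $\lambda$.

For $N$ a power of two, $S$ is an \emph{$N$-state} if $\phi,\tilde\phi$ are supported in $[-N,N]$ and
\[
\|(H_\theta-E)\phi\|\le\lambda^{-N/2},\qquad\|(H_{\tilde\theta}-E)\tilde\phi\|\le\lambda^{-N/2}.
\]
The four \emph{forms} of $S$ are $\chi=2\theta$, $2\tilde\theta$, $\theta+\tilde\theta$ and $\theta-\tilde\theta$.

\begin{lemma}\label{extend}
There are $0<\varrho<\frac1{100}$ and $N_0$, depending only on $w,\gamma,\tau$, such that the following holds for $\lambda\ge\lambda_1$ and $N\ge N_0$. Let $S$ be an $N$-state with $E/\lambda\in I$. Suppose that $\phi$ and $\tilde\phi$ have norm at least $\frac12$ on $[-\varrho N,\varrho N]$, and that
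\[
\tn{\chi+m\alpha}\ge e^{-\varrho N}\qquad\text{for all forms $\chi$ and all $|m|\le2N$.}
\]
Then there is a $2N$-state over $\theta$ within distance $\lambda^{-N/10}$ of $S$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\varrho\to0$ and $n=N\to\infty$. The exact solution that agrees with $\phi$ at $-1$ and $0$ differs from $\phi$ by $\lesssim\lambda^{-N/2}e^{L|m|}$. This is negligible for $|m|\le N/4$. Also $\phi(m)\approx1$ for some $m=o(N)$. So $\theta$ is singular, with $c=\frac14$. The same holds for $\tilde\theta$ and, by evenness, for $-\theta$ and $-\tilde\theta$.

These four points form a full system. For each of them, $0$ is the only resonant site inside $(-2N,2N)$. Let $\Lambda$ and $\tilde\Lambda$ be given by Lemma \ref{box} for $\theta$ and $\tilde\theta$, with $b=2N$.

The operator $H_{\theta,\Lambda}$ has an eigenvalue $E'$ within $\lambda^{-N/2}$ of $E$. By \eqref{sing} and (a), the function $e^{-2Lb}P_{\tilde\Lambda}(\cdot,E')$ has order one at $\tilde\theta$, and its value there is $\lesssim e^{-LN/4}$. By (O4) it has a real zero $\tilde\theta'$ with $\tilde\theta'-\tilde\theta\lesssim e^{-LN/4}$.

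By (c), the unit eigenvectors of $H_{\theta,\Lambda}$ and $H_{\tilde\theta',\tilde\Lambda}$ at $E'$, with suitable signs, are within $\lesssim e^{-LN/4}$ of $\phi$ and $\tilde\phi$. By (b), they are $\lesssim e^{-2LN}$ at the ends of the boxes. In view of \eqref{large}, we have found the required $2N$-state, a contradiction.
\end{proof}

For a tuple $S$ put
\[
\sigma=\sum_mw'(\theta+m\alpha)\phi(m)^2,\qquad\tilde\sigma=\sum_mw'(\tilde\theta+m\alpha)\tilde\phi(m)^2,\qquad\mu=-\sigma/\tilde\sigma .
\]
Call $S$ \emph{regular} if $\sigma\tilde\sigma<0$, $\mu\ne1$, and $E/\lambda$ is in the interior of $I$. The \emph{slopes} of its four forms are the nonzero numbers
\[
\dot\chi=2,\quad-2\mu,\quad1-\mu,\quad1+\mu .
\]

Let $S,S'$ be $N$-states within $2\eps$ of a regular tuple $S^\circ$, with $\eps$ small. Subtracting $\langle\phi,(H_{\theta'}-E')\phi'\rangle$ from $\langle(H_\theta-E)\phi,\phi'\rangle$ gives
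\[
(E-E')/\lambda=(\sigma(S^\circ)+O(\eps))(\theta-\theta')+O(\lambda^{-N/2}).
\]
The same holds with $\tilde\sigma$ and $\tilde\theta$. Hence, with the slopes of $S^\circ$,
\begin{equation}\label{slope}
\chi(S)-\chi(S')=(\dot\chi+O(\eps))(\theta-\theta')+O(\lambda^{-N/2}).
\end{equation}
The constants depend only on $w$ and, locally uniformly, on $\sigma(S^\circ)$ and $\tilde\sigma(S^\circ)$.

Call $S$ a \emph{Diophantine state} if it is regular, $H_\theta\phi=E\phi$, $H_{\tilde\theta}\tilde\phi=E\tilde\phi$, and
\[
\tn{\chi+m\alpha}\ge c(1+|m|)^{-3}
\]
for some $c>0$, all forms and all $m$. In this case Theorem \ref{T4} shows that $\kappa(E)=2$, and that $\phi$ and $\tilde\phi$ decay at the rate $L$.

\begin{lemma}\label{exclude}
Let $S^\circ_1,\dots,S_r^\circ$ be regular tuples. Let $\eps$ be small and then $N_1$ large, depending only on $w,\gamma,\tau,r$ and, locally uniformly, on the values $\sigma,\tilde\sigma,E/\lambda$ of these tuples. Suppose that their vectors have norm at least $\frac34$ on $[-\varrho N_1,\varrho N_1]$. Suppose also that over each point of a compact interval $J$, of length $\ell\ge e^{-\varrho N_1/2}$, there is an $N_1$-state within $\eps$ of each $S_\beta^\circ$.

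Then there are closed sets $J=\Omega_{N_1}\supset\Omega_{2N_1}\supset\cdots$ with these properties.
\begin{enumerate}
\item $J\setminus\Omega_N$ is a union of $O(N)$ intervals, of total length at most $\ell/2$.
\item Over $\Omega_N$, Lemma \ref{extend} continues the states to scale $N$. At each scale $M<N$ their forms satisfy $\tn{\chi+m\alpha}\ge\ell M^{-3}$ for $|m|\le2M$.
\item Over the nonempty set $\bigcap_N\Omega_N$, the states converge to Diophantine states with $\tn{\chi+m\alpha}\ge\frac12\ell\max(N_1,|m|)^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The continued states stay within $2\eps$ of the $S^\circ_\beta$. At scale $M$, fix $\beta$, $\chi$ and $m$. By \eqref{slope}, the set of $\theta\in\Omega_M$ that violate the inequality in (2) has diameter $O(\ell M^{-3})$. Cover each of these $O(M)$ sets by an open interval of such length, and remove the intervals to get $\Omega_{2M}$.

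Summing over dyadic $M\ge N_1$ gives (1). Since $\ell M^{-3}\ge e^{-\varrho M}$, Lemma \ref{extend} applies over $\Omega_{2M}$. After scale $M$ the forms change by $O(\lambda^{-M/10})$, which gives (3).
\end{proof}

\begin{lemma}\label{start}
If $\lambda\ge\lambda_0(w,\gamma,\tau)$, there is a Diophantine state with $\phi(0)\ne0$ and $2d/(1+\mu)\notin\Z$ for $1\le d\le4$.
\end{lemma}

\begin{proof}
Let $S^\circ=(x_1,x_2,\lambda E_*,\mathbf 1_0,\mathbf 1_0)$, where $\mathbf 1_0$ is the unit vector at the origin. Its $\mu$ is the irrational number $\mu_*$. Choose $\eps$ and $N_1$ as in Lemma \ref{exclude}, independently of $\lambda$.

For $\theta$ near $x_1$, define $\tilde\theta$ near $x_2$ by $w(\tilde\theta)=w(\theta)$. The four forms have nonzero derivatives in $\theta$. So there is an interval $J$ of length $N_1^{-2}$, as close to $x_1$ as needed when $N_1$ is large, on which $\tn{\chi+m\alpha}\ge N_1^{-2}$ for $|m|\le N_1$.

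The solutions of $w(x)=w(\theta)$ are $\pm\theta$ and $\pm\tilde\theta$. Hence $|w(\theta+m\alpha)-w(\theta)|\ge c(N_1)>0$ for $0<|m|\le N_1$, and likewise near $\tilde\theta$. For large $\lambda$, perturbation theory on $[-N_1,N_1]$ gives a simple eigenvalue $\lambda w(\theta)+O(1)$, whose unit eigenvector satisfies $|\phi(m)|\le(C/\lambda)^{|m|}$. The same is true near $\tilde\theta$. Moving $\tilde\theta$ by $O(1/\lambda)$ makes the two eigenvalues equal.

We obtain $N_1$-states over $J$ within $\eps$ of $S^\circ$, and Lemma \ref{exclude} applies.
\end{proof}

\subsection{Splitting an eigenvalue}
From now on $\lambda\ge\lambda_0$ and $\alpha$ are fixed, and $\alpha$ has unbounded partial quotients.

\begin{proposition}\label{split}
Let $S_1,\dots,S_r$ be Diophantine states over $\theta^\circ$. Let $\psi$ be the form $\theta-\tilde\theta$ of $S_1$. Suppose that each of the other $4r-1$ forms satisfies
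\begin{equation}\label{generic}
d\dot\chi/(1+\mu_1)\notin\Z,\qquad1\le d\le4r .
\end{equation}
Let $a_\pm>0$ satisfy $a_++a_-=1$ and $\mu_\pm:=a_\pm\mu_1+a_\mp/\mu_1\ne1$.

For each $\eta>0$ there is $M$ such that, for every $\eps>0$, there are a phase $\theta$ and Diophantine states $S_+,S_-,S_2',\dots,S_r'$ over $\theta$ with the following properties.
\begin{enumerate}
\item $|\theta-\theta^\circ|<\eps$, and $\tn{2\theta+m\alpha}\ge e^{-\eta|m|}$ for $|m|\ge M$.
\item $S_\beta'$ is within $\eps$ of $S_\beta$ for $\beta\geq2$.
\item The energies of $S_\pm$ are distinct and within $\eps$ of $E_1$. The values of $\mu$ and $\phi(0)^2$ for $S_\pm$ are within $\eps$ of $\mu_\pm$ and $a_\pm\phi_1(0)^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose in turn a small $\eps'\ll\eps$, large powers of two $K$ and $D$, and a large continued fraction denominator $q$ of $\alpha$. We let $q\to\infty$ along a subsequence for which the next denominator $q'$ satisfies $q'/q\to\infty$. Then, with $p/q$ the convergent, $m\alpha=mp/q+o(1/q)$ for $m=O(q)$.

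\emph{Step 1. An interval of states.}
Truncate the vectors of $S_\beta$ to $[-K,K]$ and normalize them. Since they decay at the rate $L$, this gives $K$-states over every $\theta$ with $|\theta-\theta^\circ|\le\lambda^{-K}$.

Lemma \ref{extend} continues these states to scale $K^2$. Indeed, they stay within $O(\lambda^{-K/10})$ of the $S_\beta$, so their forms satisfy
\begin{equation}\label{low}
\tn{\chi+m\alpha}\ge\tfrac c2(1+|m|)^{-3},\qquad|m|\le2K^2 .
\end{equation}
Now apply Lemma \ref{exclude} with $N_1=K^2$ and $\ell=2\lambda^{-K}$. All the resulting states are within $\eps'$ of the $S_\beta$.

\emph{Step 2. Choice of the resonance.}
Let $N_*\in[\sqrt q,2\sqrt q)$ and $N\in[q,2q)$ be powers of two, and let $N'=DN$. The set $\Omega_{N_*}$ contains an interval $J_*$ of length at least $c_K/\sqrt q$.

As $k$ runs over $(2N,4N]$, the numbers $-kp/q$ run over all multiples of $1/q$ modulo one. By \eqref{slope}, there are points $t_1,\dots,t_{4r}$ in the middle third of $J_*$ and integers $k_i\in(2N,4N]$ such that
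\[
\tn{\psi(t_i)+k_i\alpha}=O(\lambda^{-N_*/2}),
\]
and such that the numbers $-k_ip/q$ are consecutive multiples of $1/q$. Here forms are evaluated on the $N_*$-states. For any other form $\chi$,
\[
q\big(\chi(t_i)-\chi(t_{i'})\big)=(i-i')\dot\chi/(1+\mu_1)+O(\eps')+o(1).
\]
By \eqref{generic}, for $i\ne i'$ this is at distance more than $4c_0$ from $\Z$, where $c_0>0$ depends only on the slopes. So each of the $4r-1$ forms is within $2c_0/q$ of $\Z/q$ at no more than one $t_i$. Choose $t=t_i$ at which none of them is, and put $k=k_i$.

For $|\theta-t|\le q^{-\tau-1}$ and $|m|\le2N'$ we obtain
\begin{equation}\label{mid}
\tn{\chi+m\alpha}\ge c_0/q\quad(\chi\ne\psi),\qquad\tn{\psi+m\alpha}\ge c_Dq^{-\tau}\quad(m\ne k).
\end{equation}
These bounds survive changes of size $O(\lambda^{-N_*/10})$. Hence, over these $\theta$, Lemma \ref{extend} continues the first state to scale $N$ and the others to scale $N'$. By \eqref{slope} at scale $N$, there is $\theta_0=t+o(q^{-\tau-1})$ over which the first state $(\theta_0,\tilde\theta,E,\phi,\tilde\phi)$ satisfies
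\[
\tn{\theta_0+k\alpha-\tilde\theta}=O(\lambda^{-N/2}).
\]
Below, $\sigma,\tilde\sigma,\mu$ refer to this state. They are within $O(\eps')$ of their values for $S_1$.

\emph{Step 3. The avoided crossing.}
We use the asymptotic notation with $n=N$. As in Lemma \ref{extend}, the points $\pm\theta_0,\pm\tilde\theta$ form a full system. By \eqref{mid}, the resonant sites of $\theta_0$ inside $(-N',N')$ are $0$ and $k$. Take $\Lambda$ from Lemma \ref{box} with $b=N'$ and $r=2$.

The unit vectors $u=\phi$ and $\tilde u=\tilde\phi(\cdot-k)$ have disjoint supports in $[-N,5N]$. Both are mapped by $H_{\theta_0}-E$ to vectors of norm $O(\lambda^{-N/2})$. Let $\theta=\theta_0+s$ with $s$ negligible. By (c), $H_{\theta,\Lambda}$ has exactly two eigenvalues $E_-<E_+$ with $E_\pm\sim E$. Their unit eigenvectors $\phi_\pm$ are within $\lesssim|s|+\lambda^{-N/2}$ of the span of $u$ and $\tilde u$.

Let $s=\pm\lambda^{-N/4}$. Pairing the eigenvalue equations with $u$ and $\tilde u$ gives
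\begin{align*}
(E_\pm-E-\lambda s\sigma)\langle\phi_\pm,u\rangle&=o(s),\\
(E_\pm-E-\lambda s\tilde\sigma)\langle\phi_\pm,\tilde u\rangle&=o(s).
\end{align*}
Since $\sigma\tilde\sigma<0$, the number $\langle\phi_+,u\rangle^2$ tends to $1$ for one sign of $s$ and to $0$ for the other. Dirichlet eigenvalues are simple, so this number is continuous in $s$. Hence it equals $a_+$ at some $\theta_*$ with $|\theta_*-\theta_0|\le\lambda^{-N/4}$.

We claim that $E_+-E_-\ge e^{-C_1N}$, where $C_1\geq\ln\lambda$ depends only on $\lambda$ and $w$. By \eqref{wr}, the Wronskian of $\phi_+$ and $\phi_-$ is at most $E_+-E_-$. Start from a site where $|\phi_+|$ is largest and propagate. On $[-N,5N]$, the vector $\phi_-$ is then within $(E_+-E_-)e^{CN}$ of a multiple of $\phi_+$. But the two vectors are orthogonal, and each has norm $1-o(1)$ there. This proves the claim.

Consequently $\phi_\pm$ vary by $o(1)$ on the interval $J'=\{|\theta-\theta_*|\le e^{-2C_1N}\}$. On $J'$,
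\[
\phi_\pm=\nu_\pm u+\tilde\nu_\pm\tilde u+o(1),\qquad\nu_\pm^2=a_\pm,\quad\tilde\nu_\pm^2=a_\mp .
\]

\emph{Step 4. The second phases.}
For $\theta\in J'$,
\[
\lambda^{-1}\partial_\theta E_\pm=\sum_m w'(\theta+m\alpha)\phi_\pm(m)^2=\sigma_\pm+o(1),\qquad\sigma_\pm:=a_\pm\sigma+a_\mp\tilde\sigma .
\]
The equation $\sigma_\pm=0$ would give $a_\pm\mu+a_\mp/\mu=1$. So $\sigma_\pm$ is bounded away from zero when $\eps'$ is small. Thus $\theta$ is a simple zero of $e^{-2LN'}P_\Lambda(\cdot,E_\pm(\theta))$, a real function of order two.

Dividing by $z-\theta$ and using (O4), we find another real zero $\tilde\theta_\pm\sim\theta$, with $\tilde\theta_\pm\ne\theta$. Its unit eigenvector $\tilde\phi_\pm$ is also negligibly close to the span of $u$ and $\tilde u$. Self-adjointness gives
\[
\sum_m\big(w(\theta+m\alpha)-w(\tilde\theta_\pm+m\alpha)\big)\phi_\pm(m)\tilde\phi_\pm(m)=0.
\]
Dividing by $\theta-\tilde\theta_\pm$, we see that, up to sign,
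\[
\tilde\phi_\pm=\frac{\tilde\nu_\pm\tilde\sigma u-\nu_\pm\sigma\tilde u}{(a_\pm\sigma^2+a_\mp\tilde\sigma^2)^{1/2}}+o(1).
\]

By (b), the tuples $(\theta,\tilde\theta_\pm,E_\pm,\phi_\pm,\tilde\phi_\pm)$ are $N'$-states when $D\ge16$. They vary by $o(1)$ on $J'$. Up to $o(1)$, their values of $\sigma$, $\tilde\sigma$ and $\mu$ are
\[
\sigma_\pm,\qquad\frac{\sigma\tilde\sigma\,\sigma_\pm}{a_\pm\sigma^2+a_\mp\tilde\sigma^2},\qquad a_\pm\mu+a_\mp/\mu .
\]
So they are regular.

\emph{Step 5. Conclusion.}
Choose $D$ so large that $\varrho D\ge5+4C_1$ and $4C_1/D\le\eta$. Apply Lemma \ref{exclude} on $J'$, with $N_1=N'$, to the two new families and the $r-1$ old ones. This gives Diophantine states over some $\theta\in J'$, within $o(1)$ of the $N'$-states.

Properties (2) and (3) follow. The two new energies are distinct, because the eigenvectors are almost orthogonal and eigenvalues of $H_\theta$ are simple. Finally, by \eqref{low}, \eqref{mid} and the two applications of Lemma \ref{exclude},
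\[
\tn{2\theta+m\alpha}\ge
\begin{cases}
\frac c2(1+|m|)^{-3},&|m|\le2K^2,\\
\lambda^{-\sqrt{|m|}}|m|^{-3},&2K^2<|m|\le N_*,\\
c_0m^{-2},&N_*<|m|\le N',\\
e^{-\eta|m|/2}|m|^{-3},&|m|>N'.
\end{cases}
\]
The constants $c$ and $c_0$ do not depend on $\eps$. This proves (1).
\end{proof}

\noindent{\bf Proof of Theorem \ref{T3}.}
At step $i$ we have Diophantine states numbered $i,\dots,2i-1$ over a phase $\theta^{(i)}$. We require that
\begin{equation}\label{Gi}
d\dot\chi/(1+\mu_\beta)\notin\Z,\qquad1\le d\le4\beta,
\end{equation}
for each of these states $\beta$, and for each form $\chi$ of any of them other than the form $\theta-\tilde\theta$ of $\beta$. Lemma \ref{start} gives this for $i=1$.

We apply Proposition \ref{split} with $r=i$ and $\eta=1/i$, and split state $i$ into states $2i$ and $2i+1$. We take $a_+\in(\frac13,\frac23)$, as follows. The numbers $\mu_\pm$ are positive nonconstant affine functions of $a_+$, with constant positive sum. Hence every ratio $\dot\chi/(1+\mu_\beta)$ that involves $\mu_+$ or $\mu_-$ is a nonconstant rational function of $a_+$. Choose $a_+$ so that all these ratios are irrational. Then $\mu_\pm\ne1$, and \eqref{Gi} holds at step $i+1$ if $\eps$ is small.

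Let $M_i$ be the number $M$ at step $i$, enlarged so that $M_i\uparrow\infty$. It is known before $\eps$ is chosen at that step. So if the $\eps$'s decrease fast enough, $\theta^{(i)}$ converges to a phase $\theta$ with
\[
\tn{2\theta+m\alpha}\ge\tfrac12e^{-|m|/i},\qquad M_i\le|m|\le M_{i+1}.
\]
Thus $\delta(\alpha,\theta)=0$.

Let $\mathfrak m_x$ be the spectral measure of $\mathbf 1_0$ for $H_x$. It is weakly continuous in $x$. Put $m_1=\phi_1(0)^2>0$, $m_{2i}=a_+m_i$ and $m_{2i+1}=a_-m_i$, with the $a_\pm$ of step $i$. Taking the $\eps$'s small, we keep $\phi_\beta(0)^2\in(m_\beta/2,2m_\beta)$ until state $\beta$ is split.

When state $\beta$ is created, over a phase $x$, choose a compact interval $I_\beta\subset\lambda I$ with its energy in the interior. Take it inside the interval of its parent, disjoint from that of its sibling, and so short that
\[
m_\beta/2<\mathfrak m_x(\operatorname{int}I_\beta)\le\mathfrak m_x(I_\beta)<2m_\beta .
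\]
These inequalities persist under small changes of $x$. So if the later $\eps$'s are small enough, they hold at $x=\theta$, and the energy of state $\beta$ stays in the interior of $I_\beta$.

The compact set
\[
\mathcal C=\bigcap_{s\ge0}\ \bigcup_{2^s\le\beta<2^{s+1}}I_\beta
\]
then has $\mathfrak m_\theta(\mathcal C)\ge m_1/2$. It contains no atom, since $m_\beta\le(2/3)^s$ in generation $s$. As $L>0$ on $\lambda I$, the restriction of $\mathfrak m_\theta$ to $\mathcal C$ is singular continuous \cite{LS}. By Theorem \ref{T1} it gives no weight to $\Sigma_1$, so by \eqref{large} it is carried by energies with $\kappa(E)=2$. \qed

\appendix

\section{Counting Theorem}

\noindent{\bf Proof of Theorem \ref{count}.}
Suppose the sum exceeds $2\kappa$. Choose integers $0\le d_i\le\ord_{x_i}B_{-b,b}$ with $\sum_id_i=2\kappa+1$, and discard the points with $d_i=0$. Let $N=2Mn$, with $M$ a large fixed integer. Put
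\[
G=B_{0,N},\qquad Q(z)=\prod_i\ \prod_{b\le m<N-b}\big(2\sin\pi(z+m\alpha-x_i)\big)^{d_i}.
\]
Both functions have period one.

Let $\zeta=x_i-m\alpha$ be a zero of $Q$. Then $G(\zeta+z)=B_{-m,N-m}(x_i+z)$ contains $B_{-b,b}(x_i+z)$ as a factor. So the Taylor coefficients of $G$ at $\zeta$ of degree less than $d_i$ are negligible, uniformly in $\zeta$.

Distinct zeros of $Q$ are at distance at least $\rho\approx1$ from each other, because $\alpha$ is Diophantine and the $x_i$ are not linked. Write $Q(z)=(z-\zeta)^{d_i}Q_\zeta(z)$. By \eqref{sine}, $Q_\zeta(\zeta)\gtrsim1$. On the disc $|z-\zeta|\le\rho/N^2$, each of the $O(N)$ factors of $Q_\zeta$ changes by a factor $1+O(N^{-2})$. So each Taylor coefficient of $1/Q_\zeta$ at $\zeta$ is $\lesssim1$.

Take a real $x$ with $Q(x)\ne0$. Apply the residue theorem to $\pi\cot\pi(z-x)\,G(z)/Q(z)$ on the cylinder $|\im z|\le h$. This gives
\[
\|G(x)\|\le C|Q(x)|\max_{|\im z|=h}\frac{\|G(z)\|}{|Q(z)|}+|Q(x)|\sum_\zeta\|\mathrm{Res}_\zeta\| .
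\]

The residue at $\zeta$ is at most $\tn{x-\zeta}^{-d_i}$ times a negligible number. By \eqref{sine}, $|Q(x)|\tn{x-\zeta}^{-d_i}\le e^{o(n)}$. So the sum over the $O(n)$ zeros is negligible. By \eqref{sine} and (H2), the first term is at most
\[
\exp\big((2\kappa+\tfrac12)\pi hN-(2\kappa+1)\pi h(N-2b)+o(n)\big),
\]
which tends to zero if $M$ is large.

Thus $\|B_{0,N}(x)\|\le\frac12$ for all real $x$. This contradicts $\int_\T\ln\|A_{0,N}(x)\|\,dx\ge NL$. \qed

\section{Dirichlet boxes}

\noindent{\bf Proof of Lemma \ref{box}.}
Order the sites so that $k_1<\dots<k_r$. By Lemma \ref{order}, some entry $\det(B_{-b,b}\xi_-,\xi_+)$ of $B_{-b,b}$ has order $r$, where $\xi_\pm$ are coordinate vectors. This entry equals $\pm e^{-2Lb}P_\Lambda(\cdot,E)$ for an interval $\Lambda$ as in the statement. The Dirichlet conditions on $\Lambda$ say that $U(\pm b)$ is proportional to $\xi_\pm$.

(a) Expand the transfer matrices at $E'$ in powers of $E'-E$, keeping the normalization of $E$. By (H1), the term of degree $j$ is at most $K(CnK|E'-E|)^j$, where $K\approx1$. So all the matrices $B_{a,a'}$ with $a'-a=O(n)$ change by $\lesssim|E'-E|$. In particular, their orders do not change, and \eqref{tent} holds at $E'$.

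(b) For $m=k_r+\eps n$, the chosen entry equals $\det(B_{-b,m}\xi_-,\adj B_{m,b}\,\xi_+)$, and $B_{-b,m}$ has order $r$. Hence $\adj B_{m,b}\,\xi_+$ has order zero. By (O3), so does $\adj B_{k_r,b}\,\xi_+$. Since $U(m)$ is proportional to $A_{m,b}^{-1}\xi_+$, we get
\[
\|U(m)\|\lesssim\|U(k_r)\|e^{-L(m-k_r)},\qquad k_r\le m\le b .
\]
The argument to the left of $k_1$ is the same. Between the sites we use \eqref{tent} and $\|U(k_l)\|\le1$.

(c) Suppose there are $r+1$ orthonormal eigenvectors with eigenvalues $\sim E$. By \eqref{wr}, their mutual Wronskians are negligible. So at each $k_l$ their vectors $U(k_l)$ lie on one line, up to negligible errors.

Imposing $r$ linear conditions, we find a unit linear combination $\phi$ for which every $U(k_l)$ is negligible. Since $(H_{y,\Lambda}-E)\phi$ is negligible, (H1) shows that $\phi$ is negligible within distance $\eps n$ of each $k_l$, for some $\eps>0$. By (b) it is negligible everywhere else. This contradicts $\|\phi\|=1$. \qed

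\end{document}
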